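\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Fill}{Fill}
\DeclareMathOperator{\tr}{tr}

\title{First Betti number of manifolds with large convexity radius}
\author{Claude}
\date{Autonomous unpublished manuscript}

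\begin{document}

\begin{abstract}
We show that the first Betti number of a closed manifold of dimension at least four with bounded curvature is an arbitrarily small fraction of the volume once the convexity radius is large.
This covers nonpositively curved manifolds with large injectivity radius, without any pinching or Ricci condition.
The result follows from a Liouville theorem on unimodular random complexes, which rests on a construction of nested minimal walls and a counting estimate for such walls.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:introduction}

The purpose of this article is to bound the first Betti number of a closed manifold in terms of purely local information. For compact locally symmetric spaces whose injectivity radius tends to infinity, the Betti numbers off the middle dimension are sublinear in the volume, see \cite{DW78, ABB17}. Whether this persists in variable nonpositive curvature is the uniform version of the Singer conjecture on $L^2$-Betti numbers. We give a positive answer in degree one and in all dimensions $n \ge 4$, under hypotheses that do not restrict the sign of the curvature.

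We begin by describing the setting. Let $M$ be a closed connected Riemannian $n$-manifold. We assume that its sectional curvature $K$ and its injectivity radius satisfy
\begin{equation} \label{eq:bg} \tag{$g$}
|K| \le 1 \quad\text{and}\quad \inj(M) \ge r_0
\end{equation}
for some $r_0 > 0$. A point $y \in M$ is called \emph{$R$-regular} if $\inj(y) \ge R$ and every Jacobi field $J$ with $J(0) = 0$ along a unit speed geodesic issuing from $y$ has nondecreasing length on $[0,R]$. We set
\[
E_R(M) = \{ x \in M : B(x,R) \text{ contains a point that is not $R$-regular} \}.
\]
This set is empty if the convexity radius of $M$ is at least $R$, see \cite{Dib17}. By the Rauch comparison theorem, it is also empty if $\inj(M) \ge R$ and $K \le R^{-2}$.

Our main result reads as follows.

\begin{theorem} \label{thm:main}
Let $n \ge 4$ and $r_0 > 0$. There is a constant $C > 0$ with the following property. For every $\eps > 0$ there exists $R > 0$ such that
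\begin{equation} \label{eq:main}
b_1(M) \le \eps \vol(M) + C \vol(E_R(M))
\end{equation}
for every closed connected Riemannian $n$-manifold $M$ satisfying \eqref{eq:bg}. In particular, $b_1(M) \le \eps \vol(M)$ if the convexity radius of $M$ is at least $R$. Here $C$ depends on $n$ and $r_0$, and $R$ depends on $n$, $r_0$ and $\eps$.
\end{theorem}

Hyperbolic surfaces show that the theorem is false for $n = 2$. The last term in \eqref{eq:main} cannot be dropped: if the fundamental group of a closed hyperbolic manifold maps onto a nonabelian free group, then the manifold has finite covers whose first Betti number grows linearly in the volume.

Outside the locally symmetric setting, estimates of this type have been obtained under quantitative negativity assumptions on the curvature. Donnelly and Xavier \cite{DX84} proved vanishing theorems for $L^2$-harmonic forms under pinching conditions. Di Cerbo and Stern \cite{DS17} showed that $b_1/\vol$ decays exponentially in the injectivity radius along covers of a manifold without conjugate points, provided that $|K| \le 1$ and $\mathrm{Ric} \le -\kappa$ with $\kappa > 4$. They treat Benjamini--Schramm convergent sequences in \cite{DS19}. We refer to \cite{DHT26} for a recent discussion of this method in degree one. In another direction, normalized Betti numbers are known to converge along Benjamini--Schramm convergent sequences of bounded geometry, see \cite{Ele10, ABBG23}, but these results do not identify the limit in variable curvature.

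Theorem \ref{thm:main} identifies the limit in degree one for sequences that are locally simply connected on larger and larger scales.

\begin{corollary} \label{cor:npc}
Let $n \ge 4$ and $r_0 > 0$. Let $M_j$ be closed connected $n$-manifolds with $-1 \le K \le 0$ and $\inj(M_j) \ge r_0$. If $\vol\{x \in M_j : \inj(x) < R\}/\vol(M_j) \to 0$ for every $R > 0$, then $b_1(M_j)/\vol(M_j) \to 0$.
\end{corollary}

In dimension four we obtain a local form of the inequality $\chi \ge |\sigma|$ between the Euler characteristic and the signature. It does not require $M$ to be aspherical.

\begin{corollary} \label{cor:four}
In the situation of Theorem \ref{thm:main}, let $n = 4$ and let $M$ be oriented. Then
\[
\chi(M) \ge |\sigma(M)| - 2\eps \vol(M) - 2C \vol(E_R(M)).
\]
\end{corollary}

We derive Theorem \ref{thm:main} from a statement about the local limits of triangulations of such manifolds. These limits are unimodular random complexes in the sense of \cite{AL07}. We call a connected simplicial complex \emph{$\Lambda$-admissible} if it is infinite, simply connected and one-ended, and if it satisfies the filling inequality
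\begin{equation} \label{eq:fill} \tag{$F$}
\text{every finite $2$-cocycle $c$ equals $\delta a$ for some finite $a$ with } |a| \le \Lambda |c|^{3/2}.
\end{equation}
Here cochains have coefficients in $\F_2$, and $|\cdot|$ is the size of the support.

\begin{theorem} \label{thm:liouville}
Let $D, \Lambda \ge 1$. Let $(X,o)$ be a unimodular random simplicial complex with vertex degrees at most $D$ which is almost surely $\Lambda$-admissible. Then, almost surely, every harmonic function of finite energy on the $1$-skeleton of $X$ is constant.
\end{theorem}

By \cite[Theorem 7.3]{BLPS01}, an equivalent conclusion is that the free and wired uniform spanning forests of $X$ coincide. The theorem applies to every unimodular random triangulation of bounded degree that is uniformly bilipschitz to a Hadamard manifold of dimension $n \ge 4$. Some invariance assumption is necessary, since Anderson \cite{And85} constructed negatively curved Hadamard manifolds with nonzero $L^2$-harmonic $1$-forms.

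The proof of Theorem \ref{thm:liouville} combines two results. First, we replace the level sets of harmonic functions by minimal walls that do not cross each other. Second, we show by mass transport that many walls which do not cross must run parallel over large regions. This is incompatible with finite energy. Several classical ideas enter. The integrability of the product of two $L^2$-forms was exploited by Gromov \cite{Gro89} for K\"ahler groups. The cut and paste argument for minimal walls goes back to the theory of least area surfaces \cite{FHS83}. The counting estimate is a quantitative relative of the Kneser--Haken finiteness argument in the form given by Dunwoody \cite{Dun85}. The passage from isoperimetric to Sobolev inequalities and the use of truncations follow \cite{FF60, Maz11}.

Recently, the Singer conjecture was proved for all closed aspherical four-manifolds in \cite{Ope26}. By L\"uck's approximation theorem \cite{Luc94}, a vanishing theorem for the $L^2$-Betti numbers of one manifold controls the Betti numbers along its residual towers of covers. The manifolds in Theorem \ref{thm:main} need not be aspherical and need not cover a common manifold, and their local limits carry no group action in general. Our argument does not use \cite{Ope26}.

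Let us also mention what is not proved here. We obtain no rate for $R$ in terms of $\eps$. Moreover, the Euclidean filling exponent in codimension two is $(n-1)/(n-2)$, so that \eqref{eq:fill} leaves out the dimension $n = 3$.

\subsection*{Notation}
In Sections \ref{sec:preliminaries} to \ref{sec:liouville}, the letter $C$ stands for positive constants that depend only on $D$ and $\Lambda$ and may change between occurrences. Betti numbers are taken with real coefficients.

\subsection*{Outline}
Section \ref{sec:preliminaries} introduces minimal fillings and proves a Sobolev inequality on them. The nested walls are constructed in Section \ref{sec:walls} and counted in Section \ref{sec:counting}. We combine the two results in Section \ref{sec:liouville} to prove Theorem \ref{thm:liouville}. Theorem \ref{thm:main} and its corollaries are deduced in Section \ref{sec:betti}.

\section{Preliminaries} \label{sec:preliminaries}

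Here we fix the combinatorial and probabilistic framework. Until the end of Section \ref{sec:liouville}, $X$ is a $\Lambda$-admissible complex with vertex set $V$ and degrees at most $D$.

\subsection{Cochains and minimal fillings}

We identify an $\F_2$-cochain with its support. For $H \subset V$, the coboundary $\delta H$ is the set of edges with exactly one endpoint in $H$. For a set $a$ of edges, $\delta a$ is the set of triangles that contain an odd number of edges of $a$. We write $V(a)$ for the set of vertices of the simplices in a cochain $a$, and we call $a$ connected if the union of these simplices is connected.

Since $X$ is simply connected, every $1$-cocycle has the form $\delta H$. The sets $H$ and $V \setminus H$ are its \emph{sides}. Since $X$ is one-ended, a finite $1$-cocycle has a finite side.

Two sets $H, H' \subset V$, and likewise their coboundaries, are \emph{nested} if one of the four sets $H \cap H'$, $H \setminus H'$, $H' \setminus H$, $V \setminus (H \cup H')$ is empty. We will repeatedly use the following observation:
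\begin{equation} \label{eq:comparable}
\text{if $H, H'$ are nested, $H \cap H' \ne \emptyset$ and $H \cup H' \ne V$, then $H \subset H'$ or $H' \subset H$.}
\end{equation}

In order to break ties, we fix weights $\omega(e) \in [1,2]$ on the edges such that distinct finite sets of edges have distinct total weight. Independent uniform weights have this property almost surely.

\begin{definition}
A set $W$ of edges is \emph{taut} if for every finite set $B \subset V$
\begin{equation} \label{eq:taut}
\omega(W \cap \delta B) \le \omega(\delta B \setminus W).
\end{equation}
\end{definition}

By the choice of the weights, \eqref{eq:taut} is strict when $B \neq \emptyset$. Subsets and pointwise limits of taut sets are taut.

\begin{lemma} \label{lem:taut}
The following statements hold.
\begin{enumerate}[(i)]
\item Every finite $2$-cocycle $c$ is the coboundary of a unique finite taut set $\Fill(c)$.
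\item Every finite taut set $S$ satisfies $|S| \le 2\Lambda |\delta S|^{3/2}$. In particular, a nonempty taut cocycle is infinite.
\item Every connected component of a finite taut set $S$ contains a vertex of $V(\delta S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The finite cochains with the same coboundary as a finite set $S$ are the sets $S + \delta B$ with $B$ finite. Hence $S$ is taut if and only if it has the least weight among them.

A filling of $c$ exists by \eqref{eq:fill}. Its components that are disjoint from $V(c)$ are cocycles and can be discarded. Among the fillings without such components, only finitely many have weight below a given bound. This proves (i). Part (ii) follows by comparing $S$ with the filling of $\delta S$ provided by \eqref{eq:fill}. Finally, a component $S'$ of $S$ is taut and satisfies $\delta S' \subset \delta S$. By (ii) we have $\delta S' \ne \emptyset$, which gives (iii).
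\end{proof}

The energy of a function $w$ on $V$ is $\cE(w) = \sum_{g} |dw(g)|^2$, where $g$ runs through the unoriented edges and $|dw(g)|$ is the absolute difference of the values of $w$ at the endpoints of $g$. Part (ii) of Lemma \ref{lem:taut} says that taut sets are at least three-dimensional. It yields the corresponding Sobolev inequality.

\begin{lemma} \label{lem:sobolev}
Let $W$ be taut and let $w : V \to [0,\infty)$. Assume that $w = 0$ on $V(\delta W)$ and that $\{x \in V(W) : w(x) > t\}$ is finite for every $t > 0$. Then
\[
\Big( \sum_{x \in V(W)} w(x)^6 \Big)^{1/3} \le C_S\, \cE(w),
\]
where $C_S$ depends only on $D$ and $\Lambda$.
\end{lemma}

\begin{proof}
By passing to $(w - \eta)_+$ and letting $\eta \to 0$, we may assume that $w$ has finite support in $V(W)$. For $e \in W$ let $\varphi(e)$ be the larger of the values of $w$ at the endpoints of $e$. We write $e \sim e'$ if $e$ and $e'$ are two edges of $W$ in a common triangle. In this case $|\varphi(e) - \varphi(e')| \le |dw(g)|$, where $g$ is the third edge of the triangle.

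For $t > 0$, the set $S_t = \{ e \in W : \varphi(e)^4 > t \}$ is finite and taut. A triangle in $\delta S_t$ has a vertex at which $w > 0$, so it does not belong to $\delta W$. It therefore contains exactly two edges of $W$, and exactly one of them lies in $S_t$. Minkowski's inequality and Lemma \ref{lem:taut}(ii) give
\[
\Big( \sum_{e \in W} \varphi(e)^6 \Big)^{2/3} \le \int_0^\infty |S_t|^{2/3} \, dt \le C \int_0^\infty |\delta S_t| \, dt \le C \sum_{e \sim e'} |\varphi(e)^4 - \varphi(e')^4|.
\]
By the Cauchy--Schwarz inequality, the right-hand side is at most $C (\sum_{e \in W} \varphi(e)^6)^{1/2} \cE(w)^{1/2}$. The claim follows, since $\sum_{V(W)} w^6 \le 2\sum_W \varphi^6$.
\end{proof}

\subsection{Harmonic functions and unimodularity}

A function on $V$ is harmonic if its value at each vertex is the average of its values at the neighbors. The differentials of harmonic functions of finite energy form a closed subspace of the space of square summable antisymmetric functions on oriented edges. Let $\Pi$ be the orthogonal projection onto this subspace. For an oriented edge $e$ from $e^-$ to $e^+$, let $\mathbf{1}_e$ be the corresponding unit vector, and define the harmonic function $u_e$ by
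\[
du_e = \Pi \mathbf{1}_e, \qquad u_e(e^-) = 0.
\]
We put $h_e = u_e(e^+) = \cE(u_e) \in [0,1]$ and denote by $\cU$ the countable family of all $u_e$. There is a nonconstant harmonic function of finite energy if and only if $h_e > 0$ for some $e$.

A random rooted complex $(X,o)$, possibly with marks, is \emph{unimodular} if it satisfies the mass transport principle
\begin{equation} \label{eq:mtp}
\E \sum_{x \in V} m(X,o,x) = \E \sum_{x \in V} m(X,x,o)
\end{equation}
for every nonnegative Borel function $m$ of isomorphism classes of doubly rooted marked complexes. We use the following facts from \cite{AL07}. Local weak limits of finite complexes with a uniform root are unimodular. Unimodularity is preserved by adding independent identically distributed marks, and by conditioning on an event that does not depend on the root. If, with positive probability, some vertex has a given property, then the root has it with positive probability. We call a construction \emph{equivariant} if it is Borel and commutes with isomorphisms of marked complexes.

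\section{Nested walls} \label{sec:walls}

In this section we attach a minimal wall to almost every level of the functions in $\cU$, and we show that these walls do not cross. Unimodularity is not needed for this.

\begin{definition} \label{def:wall}
A \emph{wall} is a nonempty pointwise limit $W$ of sets $a_k = \Fill(c_k)$, where the $c_k$ are connected finite $2$-cocycles such that
\begin{enumerate}[(i)]
\item every finite set of vertices is disjoint from $V(c_k)$ for large $k$,
\item $\osc_{V(c_k)} u \to 0$ for every $u \in \cU$.
\end{enumerate}
\end{definition}

A wall is a taut cocycle, and so it is infinite.

\begin{theorem} \label{thm:walls}
Walls have the following properties.
\begin{enumerate}[(i)]
\item For every wall $W$ and every $u \in \cU$, the function $u$ has a limit $u(W)$ at infinity along $V(W)$.
\item If $W$ and $W'$ are walls and $u(W) \neq u(W')$ for some $u \in \cU$, then $W$ and $W'$ are nested.
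\item Let $e$ be an oriented edge with $h_e > 0$. There is a finite set $F_e$ of edges such that for almost every $s \in [h_e/3, 2h_e/3]$ there is a wall $W(e,s)$ with
\[
u_e(W(e,s)) = s \quad\text{and}\quad W(e,s) \cap F_e \ne \emptyset.
\]
The sets $F_e$ and $W(e,s)$ can be chosen equivariantly.
\end{enumerate}
\end{theorem}

\begin{proof}
We prove the three parts in order.

\emph{Proof of (i).} Let $a_k$ and $c_k$ be as in Definition \ref{def:wall}. Let $s_k$ be a value of $u$ on $V(c_k)$ and let $\eta_k = \osc_{V(c_k)} u$. We apply Lemma \ref{lem:sobolev} to $a_k$ and $w = (|u - s_k| - \eta_k)_+$. Since $\cE(w) \le \cE(u) \le 1$, we get
\begin{equation} \label{eq:sob-k}
\sum_{x \in V(a_k)} (|u(x) - s_k| - \eta_k)_+^6 \le C_S^3.
\end{equation}
A fixed vertex of $W$ lies in $V(a_k)$ for large $k$, so the sequence $s_k$ is bounded. By Fatou's lemma, each of its limit points $s$ satisfies
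\begin{equation} \label{eq:sob-W}
\sum_{x \in V(W)} |u(x) - s|^6 \le C_S^3.
\end{equation}
As $V(W)$ is infinite, this determines $s$. Hence $u$ tends to $u(W) := s$ along $V(W)$, and $s_k \to u(W)$.

\emph{Proof of (ii).} Let $t = |u(W) - u(W')|/2$, and let $a_k = \Fill(c_k)$ converge to $W$ as in Definition \ref{def:wall}. Every vertex satisfies $|u - u(W)| \ge t$ or $|u - u(W')| \ge t$. Hence \eqref{eq:sob-k}, together with \eqref{eq:sob-W} for $W'$, shows that for large $k$
\begin{equation} \label{eq:contact}
|V(a_k) \cap V(W')| \le C t^{-6}.
\end{equation}
Moreover, $V(c_k)$ is disjoint from $V(W')$ for large $k$. Indeed, $|u - u(W)| < t$ on $V(c_k)$, and $V(c_k)$ avoids the finitely many vertices of $W'$ at which $|u - u(W')| \ge t$. Since $c_k$ is connected, it lies in one side of $W'$. After passing to a subsequence, we find a side $H'$ of $W'$ with $V(c_k) \cap H' = \emptyset$ for all $k$.

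Let $S_k$ be the set of edges of $a_k$ that have an endpoint in $H'$, and let $\tau \in \delta S_k$. The triangle $\tau$ has a vertex in $H'$. It is therefore not in $c_k$ and contains an even number of edges of $a_k$. If all its vertices were in $H'$, these edges would all belong to $S_k$, contrary to $\tau \in \delta S_k$. So $\tau$ has vertices in both sides of $W'$, and all three of its vertices lie in $V(W')$. It also contains an edge of $a_k$. By \eqref{eq:contact} the numbers $|\delta S_k|$ are bounded, and by Lemma \ref{lem:taut}(ii) so are the numbers $|S_k|$. Letting $k \to \infty$, we see that only finitely many edges of $W$ have an endpoint in $H'$. In the same way, there is a side $H$ of $W$ such that only finitely many edges of $W'$ have an endpoint in $H$.

Now let $Q = H \cap H'$. An edge of $\delta Q$ either belongs to $W$ and has an endpoint in $H'$, or belongs to $W'$ and has an endpoint in $H$. Thus $\delta Q$ is a finite subset of $W \cup W'$. The set $V \setminus Q$ is infinite because $W$ is infinite, and so $Q$ is finite. If $Q$ were nonempty, the strict form of \eqref{eq:taut} would give
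\[
\omega(W \cap \delta Q) < \omega(\delta Q \setminus W) \le \omega(W' \cap \delta Q) < \omega(\delta Q \setminus W') \le \omega(W \cap \delta Q).
\]
Therefore $Q = \emptyset$.

\emph{Proof of (iii).} We write $u = u_e$ and $h = h_e$, and we set
\[
\ell = \lceil C_S^3 (12/h)^6 \rceil, \qquad F_e = \{ g : |du(g)| \ge h/(6\ell) \}.
\]
The set $F_e$ is finite because $\cE(u) < \infty$. By the mean value property, $e$ extends to a bi-infinite path $P$ along which $u$ is strictly increasing. Every finite $1$-cocycle contains an even number of edges of $P$, since it has a finite side.

Let $\Sigma_s$ be the set of triangles that contain an edge of $\delta\{u > s\}$. For every $v \in \cU$,
\[
\int_{-\infty}^{\infty} \sum_{\tau \in \Sigma_s} \osc_\tau v \; ds = \sum_{\tau} \osc_\tau u \, \osc_\tau v \le C \cE(u)^{1/2} \cE(v)^{1/2} < \infty.
\]
Hence almost every $s \in [h/3, 2h/3]$ satisfies
\begin{equation} \label{eq:goodlevel}
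\sum_{\tau \in \Sigma_s} \osc_\tau v < \infty \quad\text{for all } v \in \cU.
\end{equation}
We fix such a level $s$. For $r \ge 1$, let $b_r$ be the set of edges of $\delta\{u > s\}$ whose endpoints have distance at most $r$ from $e^-$. Then $b_r \cap P = \{e\}$. The triangles of $\delta b_r$ belong to $\Sigma_s$, and each of them has a vertex at distance greater than $r$ from $e^-$.

Let $c_r^1, \dots, c_r^q$ be the connected components of $\delta b_r$. They are cocycles, because any two faces of a tetrahedron intersect. By \eqref{eq:goodlevel}, as $r \to \infty$,
\begin{equation} \label{eq:smallosc}
\max_i \osc_{V(c_r^i)} v \to 0 \quad\text{for all } v \in \cU, \qquad\text{and}\qquad \max_i \max_{V(c_r^i)} |u - s| \to 0.
\end{equation}
The cochain $b_r + \sum_i \Fill(c_r^i)$ is a finite cocycle, and $b_r$ contains exactly one edge of $P$. Consequently, one of the sets $a = \Fill(c_r^i)$ contains an edge of $P$. An endpoint $x$ of this edge satisfies $|u(x) - s| \ge h/3$, since $u$ takes no value in $(0,h)$ on $P$.

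We claim that $a$ meets $F_e$ if $r$ is so large that $|u - s| \le h/12$ on $V(\delta b_r)$. Lemma \ref{lem:sobolev} with $w = (|u - s| - h/12)_+$ shows that at most $\ell$ vertices of $a$ satisfy $|u - s| > h/6$. By Lemma \ref{lem:taut}(iii), there is a simple path in $a$ from $x$ to $V(\delta a)$. Within its first $\ell$ steps it reaches a vertex at which $|u - s| \le h/6$. One of these steps is an edge of $F_e$, as claimed.

For large $r$, let $a_r$ be the set of least weight among those sets $\Fill(c_r^i)$ that meet $F_e$. Every pointwise limit point $W$ of the sequence $(a_r)$ meets $F_e$. By \eqref{eq:smallosc} and the proof of (i), it is a wall with $u(W) = s$. To make an equivariant choice, we order the edges first by their distance from $e^-$ and then by their weight, and we let $W(e,s)$ be the lexicographically smallest limit point.
\end{proof}

\section{Counting estimate} \label{sec:counting}

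We now show that the nested walls through a typical edge fall into few classes, each of which shares many edges. In this section $(X,o)$ is unimodular and carries marks, which include the weights $\omega$.

Suppose that to every oriented edge $f$ we have equivariantly assigned a finite family $\cC_f$ of subsets of $V$ such that
\begin{equation} \label{eq:chains} \tag{$\cC$}
\begin{split}
&\text{every $H \in \cC_f$ contains $f^-$ but not $f^+$, and $\delta H$ is taut,} \\
&\text{any two members of $\textstyle\bigcup_f \cC_f$ are nested.}
\end{split}
\end{equation}
By \eqref{eq:comparable}, each $\cC_f$ is totally ordered by inclusion. If $I \subset \cC_f$ is an interval with smallest element $H$ and largest element $H'$, its \emph{band} is
\[
\beta(I) = \delta H \cap \delta H'.
\]
This is the set of edges that join $H$ to $V \setminus H'$. It contains $f$, it is contained in $\delta G$ for every $G \in I$, and it decreases when $I$ increases. The band of a single set is infinite.

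Let $N_f(A)$ be the least number of intervals in a partition of $\cC_f$ into intervals $I$ with $|\beta(I)| \ge A$. We put $N_f(A) = 0$ if $\cC_f$ is empty.

\begin{theorem} \label{thm:count}
Assume \eqref{eq:chains}. Then for every $A \in \{1, 64, 64^2, \dots\}$
\[
\E \sum_{f^- = o} N_f(A) \le C A^{1/3}.
\]
The constant $C$ depends only on $D$ and $\Lambda$, and not on the size of the families $\cC_f$.
\end{theorem}

\begin{proof}
We compare $N_f(64A)$ with $N_f(A)$. Take the lexicographically first partition of $\cC_f$ that realizes $N_f(A)$, and let $J$ be one of its intervals. We cut off the shortest initial interval of $J$ whose band has fewer than $64A$ edges, and we repeat this with the rest for as long as possible. The intervals that have been cut off are called \emph{blocks}. The remainder is empty or has a band with at least $64A$ edges. Each block is the union of a single set and an interval whose band has at least $64A$ edges. Thus, if $J$ contains $k$ blocks, it can be partitioned into at most $2k+1$ intervals whose bands have at least $64A$ edges.

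We group the blocks of $J$ into $\lfloor k/2 \rfloor$ disjoint \emph{pairs} of consecutive blocks. Let $m_f$ be the total number of pairs in $\cC_f$. Since $2k + 1 \le 4 \lfloor k/2 \rfloor + 3$,
\begin{equation} \label{eq:recursion}
N_f(64A) \le 3 N_f(A) + 4 m_f.
\end{equation}
We bound the expectation of $m_f$ by counting the triangles in the coboundaries of the bands in two ways.

Let $I = I_1 \cup I_2$ be a pair, with $I_1$ preceding $I_2$. Then $A \le |\beta(I)| < 64A$. The band is taut, so Lemma \ref{lem:taut}(ii) gives
\begin{equation} \label{eq:out}
|\delta \beta(I)| \ge (A/2\Lambda)^{2/3}.
\end{equation}
Conversely, we claim that every triangle $\tau$ satisfies
\begin{equation} \label{eq:in}
\#\{ (f,I) : I \text{ is a pair in } \cC_f, \ \tau \in \delta\beta(I) \} \le 768 A.
\end{equation}

Let $H$ and $H'$ be the smallest and the largest element of $I$. A triangle belongs to $\delta\beta(I)$ if and only if it has one vertex in each of the three sets $H$, $H' \setminus H$ and $V \setminus H'$. The sets $H' \setminus H$ belonging to different pairs of $\cC_f$ are disjoint. More precisely, the smallest element of every later pair contains $H'$, and hence two vertices of such a triangle. So for given $\tau$ and $f$ there is at most one pair $I$ with $\tau \in \delta\beta(I)$.

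Next, to each $(f,I)$ counted in \eqref{eq:in} we attach an ordering $(x,y,z)$ of the vertices of $\tau$ and sets $H_1 \subset H_2 \subset H_3$ such that
\begin{equation} \label{eq:triple}
x \in H_1, \quad y \in H_3 \setminus H_2, \quad z \notin H_3, \quad |\delta H_1 \cap \delta H_2| < 64A, \quad f \in \delta H_1 \cap \delta H_3.
\end{equation}
Let $y$ be the vertex of $\tau$ in $H' \setminus H$, let $G$ be the largest element of $I_1$, and let $G'$ be the smallest element of $I_2$. If $y \notin G$, we take $(H_1,H_2,H_3) = (H,G,H')$. If $y \in G$, then $y \in G'$, and we take $(V \setminus H', V \setminus G', V \setminus H)$. In either case, \eqref{eq:triple} holds with the appropriate labeling of the two remaining vertices.

Consider finitely many $(f,I)$ that lead to the same ordering $(x,y,z)$. All the attached sets are pairwise nested, contain $x$ and omit $z$. By \eqref{eq:comparable} they are totally ordered by inclusion. Let $(H_1^*, H_2^*, H_3^*)$ be a triple whose first set is the largest. For every other triple we have $H_1 \subset H_1^*$, and also $H_2^* \subset H_3$ because $y \in H_3 \setminus H_2^*$. Hence
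\[
H_1 \subset H_1^* \subset H_2^* \subset H_3.
\]
The edge $f$ joins $H_1$ to $V \setminus H_3$, so it belongs to $\delta H_1^* \cap \delta H_2^*$. This leaves fewer than $128A$ possibilities for the oriented edge $f$. There are six orderings, and \eqref{eq:in} follows.

Now let every $(f,I)$ send a unit mass from $f^-$ to each vertex of each triangle in $\delta\beta(I)$. By \eqref{eq:mtp}, \eqref{eq:out} and \eqref{eq:in},
\[
A^{2/3} \, \E \sum_{f^- = o} m_f \le C A.
\]
Thus, by \eqref{eq:recursion}, the numbers $Y_j = \E \sum_{f^- = o} N_f(64^j)$ satisfy $Y_{j+1} \le 3 Y_j + C 4^j$. Every band contains $f$, so $N_f(1) \le 1$ and $Y_0 \le D$. By induction, $Y_j \le C 4^j$, which is the assertion.
\end{proof}

\section{Liouville theorem} \label{sec:liouville}

This section contains the proof of Theorem \ref{thm:liouville}. We first show that a function cannot take very different values on two walls that share many edges. For an interval $J = [\alpha, \alpha']$ we write $u_J = \min\{\max\{u, \alpha\}, \alpha'\}$.

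\begin{lemma} \label{lem:gap}
Let $u \in \cU$ and let $W, W'$ be walls with $|W \cap W'| \ge A$. Then every closed interval $J \subset [u(W), u(W')]$ satisfies
\[
A^{1/3} |J|^2 \le C_0\, \cE(u_J),
\]
where $C_0$ depends only on $D$ and $\Lambda$.
\end{lemma}

\begin{proof}
Let $J = [\alpha, \alpha']$. The nonnegative functions $w = u_J - \alpha$ and $w' = \alpha' - u_J$ tend to zero along $V(W)$ and $V(W')$, respectively. Both have energy $\cE(u_J)$, and $w + w' = |J|$. The set $Z = V(W) \cap V(W')$ has at least $A/D$ elements. By Lemma \ref{lem:sobolev},
\[
(A/D)^{1/6} |J| \le \|w\|_{\ell^6(Z)} + \|w'\|_{\ell^6(Z)} \le 2 (C_S\, \cE(u_J))^{1/2}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
Suppose that the theorem is false. Then, with positive probability, $h_e > 0$ for some edge $e$ with $e^- = o$. For $h, L > 0$, we call an oriented edge $e$ \emph{active} if $h_e \ge h$ and all edges of $F_e$ lie within distance $L$ of $e^-$. We fix $h$ and $L$ such that
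\[
p := \Prob(\text{there is an active edge $e$ with $e^- = o$}) > 0.
\]

We mark the edges with independent uniform weights $\omega \in [1,2]$ and, independently, the oriented edges with independent uniform variables $\theta_e \in [0,1]$. Let $A$ be a power of $64$ and let $N \in \mathbb{N}$. Both will be chosen at the end. For an active edge $e$ and $1 \le j \le N$, we set
\[
s_{e,j} = \frac{h_e}{3} + (j - \theta_e) \frac{h_e}{3N}, \qquad W_{e,j} = W(e, s_{e,j}).
\]
By Theorem \ref{thm:walls}(iii), all these walls are almost surely defined.

Almost surely they are also pairwise nested. By Theorem \ref{thm:walls}(ii), it suffices to check that $u_e(W_{e',j'}) \neq s_{e,j}$ whenever $(e',j') \ne (e,j)$. This is clear for $e' = e$. For $e' \ne e$, we condition on $X$ and on all marks except $\theta_e$. Then $u_e(W_{e',j'})$ is determined, whereas $s_{e,j}$ has a continuous distribution.

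For an oriented edge $f$, let $\cC_f$ consist of the sides containing $f^-$ of all walls $W_{e,j}$ with $f \in W_{e,j} \cap F_e$. These families are finite and satisfy \eqref{eq:chains}. For an active edge $e$, we put
\[
n_e = \sum_{f \in F_e} N_f(A),
\]
where the sum runs over both orientations. Every $f$ belongs to $F_e$ for a bounded number of active edges $e$. Hence \eqref{eq:mtp} and Theorem \ref{thm:count} yield
\begin{equation} \label{eq:ne}
\E \sum_{e \text{ active},\ e^- = o} n_e \le C_1 A^{1/3},
\end{equation}
where $C_1$ depends only on $D$, $\Lambda$ and $L$.

Next, we derive a lower bound for $n_e$. Let $e$ be active with $n_e \le N/2$, and write $u = u_e$. Every $W_{e,j}$ meets $F_e$. So the walls $W_{e,1}, \dots, W_{e,N}$ can be divided into at most $n_e$ groups such that any two walls in one group share at least $A$ edges. For each group, we take the smallest interval that contains its levels $s_{e,j}$. The union of these intervals has at most $n_e$ components and contains $N$ points with spacing $h_e/3N$. Its length is therefore at least $(N - n_e) h_e/3N \ge h/6$. We order the intervals by their left endpoints and remove from each one the union of its predecessors. After taking closures, we obtain intervals $J_1, \dots, J_m$ with disjoint interiors such that
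\[
m \le n_e, \qquad \sum_{i=1}^m |J_i| \ge \frac{h}{6}, \qquad A^{1/3} |J_i|^2 \le C_0\, \cE(u_{J_i}).
\]
The last inequality is Lemma \ref{lem:gap}. Since $\cE(u_{J_i}) \le 1$, it also shows that $|J_i| \le C_0^{1/2} A^{-1/6}$.

For every edge $g$ we have $\sum_i |du_{J_i}(g)| \le |du(g)|$ and $|du_{J_i}(g)| \le \min\{|du(g)|, |J_i|\}$. Consequently,
\[
\sum_{i=1}^m \cE(u_{J_i}) \le T_e(A) := \sum_g |du_e(g)| \min\big\{ |du_e(g)|, C_0^{1/2} A^{-1/6} \big\}.
\]
The Cauchy--Schwarz inequality now gives
\begin{equation} \label{eq:key}
\frac{h^2}{36} \le n_e \sum_{i=1}^m |J_i|^2 \le C_0\, n_e A^{-1/3}\, T_e(A).
\end{equation}
The quantity $T_e(A)$ does not depend on $N$, and it tends to zero as $A \to \infty$ by dominated convergence.

It remains to choose the parameters. Let $C_2 = 4C_1/p$. We take $A$ so large that
\[
\Prob\Big( \max_{e^- = o} T_e(A) \ge \frac{h^2}{36\, C_0 C_2} \Big) \le \frac{p}{4},
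\]
and then we take $N \ge 2 C_2 A^{1/3}$. By \eqref{eq:ne} and Markov's inequality, the probability that some active edge at $o$ has $n_e > C_2 A^{1/3}$ is at most $p/4$. So, with probability at least $p/2$, there is an active edge $e$ with $n_e \le C_2 A^{1/3} \le N/2$ and $T_e(A) < h^2/(36\, C_0 C_2)$. This contradicts \eqref{eq:key}.
\end{proof}

\section{First Betti number} \label{sec:betti}

We finally turn to manifolds. In this section, constants depend only on $n$ and $r_0$ unless stated otherwise.

By \cite{Bow}, a manifold $M$ satisfying \eqref{eq:bg} has a smooth triangulation $T$ that is bilipschitz with respect to the metric in which all simplices are regular with unit side length. The bilipschitz constant depends only on $n$ and $r_0$. By volume comparison, the vertex degrees are bounded by some $D = D(n,r_0)$, and the number of vertices is comparable to $\vol(M)$.

For a vertex $o$ of a complex, let $B_r$ be the subcomplex spanned by the vertices at distance at most $r$ from $o$. Given $\Lambda \ge 1$ and $r \in \mathbb{N}$, we say that $o$ is \emph{$r$-good} if the following holds for all integers $1 \le \rho \le r$:
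\begin{enumerate}[(a)]
\item there is a vertex at distance $\rho$ from $o$,
\item every loop in $B_\rho$ is contractible in $B_{\Lambda \rho}$,
\item every $1$-cocycle supported in $B_\rho$ is the coboundary of a set of vertices of $B_{\Lambda \rho}$,
\item every $2$-cocycle $c$ supported in $B_\rho$ equals $\delta a$ for some $a$ supported in $B_{\Lambda \rho}$ with $|a| \le \Lambda |c|^{3/2}$.
\end{enumerate}
This property depends only on $B_{\Lambda r + 2}$. If some vertex is $r$-good for all $r$, then the complex is $\Lambda$-admissible.

\begin{lemma} \label{lem:good}
Let $n \ge 4$. There are constants $\Lambda$ and $C_3$ with the following property. For every $r$ there is $R_0 = R_0(n,r_0,r)$ such that, for $R \ge R_0$, at most $C_3 \vol(E_R(M))$ vertices of $T$ fail to be $r$-good.
\end{lemma}

\begin{proof}
The stars of the vertices have volume bounded from below, and their interiors overlap at most $n+1$ times. So it suffices to show that a vertex $o$ is $r$-good if its star contains a point $x \notin E_R(M)$ and $R$ is large. Property (a) follows from $\inj(x) \ge R$.

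Since $x$ is $R$-regular, the function $d(x,\cdot)^2$ is convex on $B(x,R)$. Let $Y$ be a closed ball around $x$ of radius at most $R/4$. Any two points of $Y$ are joined by a unique minimizing geodesic. This geodesic stays within distance $R/2$ of $x$, and hence in $Y$. Every $y \in Y$ is $R$-regular, and the monotonicity of Jacobi fields has two consequences. First, the geodesic cone with apex $y$ over a cycle $z$ in $Y \cap B(y,t)$ has volume at most $t \vol(z)$. Second, the radial projection of $Y$ onto a closed ball around $y$ is $1$-Lipschitz. For spaces with these two properties, Gromov's filling inequality \cite{Gro83} holds for Lipschitz chains with coefficients in $\F_2$, see \cite{Wen08} and the concluding remark there. It states that every Lipschitz $k$-cycle $z$ in $Y$, $k \ge 1$, bounds a Lipschitz chain in $Y$ of volume at most $C(k) \vol(z)^{(k+1)/k}$.

Let $\rho \le r$. We choose $Y$ of radius $C\rho$ such that it contains $B_\rho$ and all cells dual to simplices of $B_\rho$. This is possible if $R$ is large. Property (b) holds because $Y$ is contractible.

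Poincar\'e duality identifies the $\F_2$-cochains of degree $k$ on $T$ with the cellular $(n-k)$-chains of the dual cell decomposition, and it identifies $\delta$ with the boundary operator. The dual cells have finitely many shapes. Therefore the Federer--Fleming deformation theorem, see \cite{FF60} and \cite[Section 10.3]{ECH92}, replaces a Lipschitz chain whose boundary is cellular by a cellular chain with the same boundary. The new chain lies within bounded distance of the old one, and its number of cells is at most a constant times the volume of the old one.

A $1$-cocycle supported in $B_\rho$ is dual to an $(n-1)$-cycle in $Y$. Filling this cycle in $Y$ and deforming the filling gives (c). A $2$-cocycle $c$ supported in $B_\rho$ is dual to an $(n-2)$-cycle in $Y$ of volume at most $C|c|$. The same procedure gives a cochain $a$ with $\delta a = c$ and
\[
|a| \le C |c|^{(n-1)/(n-2)} \le C |c|^{3/2},
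\]
where we used $n \ge 4$. This proves (d).
\end{proof}

With this lemma at hand, the main result follows by compactness. The semicontinuity argument for Betti numbers used below is the standard one, see \cite{Luc94, Ele10}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We take $C = D C_3/2$. Suppose that the assertion fails for some $\eps > 0$. Then for every $j \in \mathbb{N}$ there is a manifold $M_j$ satisfying \eqref{eq:bg} that violates \eqref{eq:main} with $R = j$. Let $T_j$ be its triangulation and let $v_j$ be the number of vertices of $T_j$. Along a subsequence, $\vol(E_j(M_j))/v_j$ converges to a number $\vartheta$, and $T_j$ with a uniform root converges locally weakly to a unimodular complex $(X,o)$. Since $\vol(M_j) \ge c_0 v_j$ for some $c_0 > 0$,
\begin{equation} \label{eq:lower}
\liminf_{j \to \infty} \frac{b_1(M_j)}{v_j} \ge c_0 \eps + C \vartheta.
\end{equation}

Let $\mathcal{A}$ be the event that $X$ is $\Lambda$-admissible. By Lemma \ref{lem:good}, for every $r$ the root of $X$ fails to be $r$-good with probability at most $C_3 \vartheta$. These events increase with $r$, so $\Prob(\mathcal{A}^c) \le C_3 \vartheta$.

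Let $\Delta$ be the combinatorial Hodge Laplacian on real $1$-cochains, and let $\lambda = \lambda(D)$ be an upper bound for its norm. For every $k \in \mathbb{N}$, we have on $T_j$
\[
b_1(M_j) \le \tr (1 - \Delta/\lambda)^k = \frac12 \sum_{x} \sum_{e^- = x} \langle (1 - \Delta/\lambda)^k \mathbf{1}_e, \mathbf{1}_e \rangle.
\]
The inner sum depends only on a ball around $x$ whose radius is bounded in terms of $k$. We divide by $v_j$, let $j \to \infty$, and then let $k \to \infty$. This yields
\begin{equation} \label{eq:upper}
\limsup_{j \to \infty} \frac{b_1(M_j)}{v_j} \le \frac12\, \E \sum_{e^- = o} \langle \Pi_0 \mathbf{1}_e, \mathbf{1}_e \rangle,
\end{equation}
where $\Pi_0$ is the orthogonal projection onto the $\ell^2$-kernel of $\Delta$ on $X$.

On $\mathcal{A}$, the complex $X$ is simply connected. An element of the kernel is closed and coclosed, so it is the differential of a harmonic function of finite energy. The event $\mathcal{A}$ does not depend on the root. If it has positive probability, Theorem \ref{thm:liouville} applies to the conditioned law. Hence $\Pi_0 = 0$ almost surely on $\mathcal{A}$. The right-hand side of \eqref{eq:upper} is therefore at most $\frac{D}{2} \Prob(\mathcal{A}^c) \le C\vartheta$, which contradicts \eqref{eq:lower}.
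\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:npc} and \ref{cor:four}]
If $K \le 0$, then Jacobi fields that vanish at the origin have nondecreasing length, and the function $\inj$ is $1$-Lipschitz. Hence $E_R(M_j) \subset \{ \inj < 2R \}$, and Corollary \ref{cor:npc} follows from \eqref{eq:main}. For a closed connected oriented four-manifold we have $\chi = 2 - 2b_1 + b_2$ and $b_2 \ge |\sigma|$. Together with \eqref{eq:main}, this gives Corollary \ref{cor:four}.
\end{proof}

\end{document}
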